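# Fourier–Mukai partners of K3 surfaces need not be L-equivalent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the Kuznetsov–Shinder conjecture for K3 surfaces. Outside fourteen explicit degrees, a very general polarized K3 surface is determined among K3 surfaces by its class in the localized Grothendieck ring of varieties. The obstruction is a new additive invariant with values in the Picard group of a modular curve. The same framework shows that the localized Grothendieck ring does not inject into its completion, which answers a question of Denef and Loeser.

## 1. Introduction

Let $(X,H)$ be a complex K3 surface with a primitive polarization of degree $2d$. For $rs=d$, Mukai's moduli space of sheaves $M(r,H,s)$ is again a K3 surface. Madonna and Nikulin [MN] studied, for $r=s$, when it is isomorphic to $X$. When it is a fine moduli space, it is at least derived equivalent to $X$.

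Put $\mathbb L=[\mathbb A^1]$ and $\mathcal M_k=K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. Two varieties are *L-equivalent* if they have the same class in $\mathcal M_k$. Using the Madonna–Nikulin criterion, Kuznetsov and Shinder found non-isomorphic L-equivalent K3 surfaces. They conjectured that derived equivalent simply connected smooth projective varieties are always L-equivalent, and singled out the case of K3 surfaces [KS, Conjecture 1.6 and §1.2].

**Previous results.**

- The conjecture holds for general K3 surfaces of degree 12 [HL, IMOU], and for several families of pairs of higher Picard rank [KS, KKM, SZ].
- Its analogue fails for abelian varieties [E, IMOU]. Meinsma disproved it for hyperkähler manifolds of higher dimension [M1].
- Conversely, a K3 surface that is L-equivalent to a very general polarized K3 surface $X$ is derived equivalent to $X$ [M2].

These counterexamples are detected by the Grothendieck group of integral Hodge structures. That group cannot distinguish derived equivalent K3 surfaces, because their Mukai lattices $H^2\oplus\mathbb Z(-1)^2$ are isomorphic. To my knowledge, the conjecture has remained open for K3 surfaces.

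**New results.** Write $e\|d$ if $e\mid d$ and $\gcd(e,d/e)=1$. If $\mathrm{Pic}X=\mathbb ZH$, the Fourier–Mukai partners of $X$ are the surfaces $X_e=M(e,H,d/e)$ with $e\|d$. The only repetitions are $X_e\cong X_{d/e}$ [O, HLOY].

Let $w_e$ be the Atkin–Lehner involutions of $\Gamma_0(d)$, and put $\Gamma=\langle\Gamma_0(d),w_d\rangle$. Let $C=X_0^+(d)$ be the compactification of $\Gamma\backslash\mathbb H$, and let $\infty_e\in C$ be the cusp $w_e\infty$.

**Theorem A.** *Let $d\ge2$ and let $(X,H)$ be very general of degree $2d$. If $\sum_{e\|d} n_e[X_e]=0$ in $K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)$, with $n_e\in\mathbb Z$, then $\sum n_e\infty_e$ is a principal divisor on $X_0^+(d)$.*

**Corollary.** *Let $X$ be very general of degree $2d$, where*
$$d\notin\{6,10,12,14,15,18,20,21,24,26,35,36,39,50\}.$$
*Then non-isomorphic Fourier–Mukai partners of $X$ are never L-equivalent. Every K3 surface L-equivalent to $X$ is isomorphic to $X$.*

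The first counterexample obtained is a very general $X$ of degree 44 together with $M(2,H,11)$.

*Proof of the Corollary.* If $d$ is $1$ or a prime power, then $X$ is its only partner. The listed numbers are exactly the other $d$ for which $C$ has genus zero. This follows from the list of curves $X_0(d)$ of genus at most one and from Ogg's list of hyperelliptic involutions [Ogg].

The cusp $w_e\infty$ of $\Gamma_0(d)$ has denominator $d/e$. Hence $\infty_e=\infty_{e'}$ only if $e'\in\{e,d/e\}$. Distinct points on a curve of positive genus are not linearly equivalent, so Theorem A gives the first claim. The second then follows from [M2]. ∎

Let $F_m\subset\mathcal M_k$ be spanned by the classes $[V]\mathbb L^{-i}$ with $\dim V-i\le m$. Motivic integrals take values in $\widehat{\mathcal M}_k=\varprojlim\mathcal M_k/F_{-m}$. The question whether $\mathcal M_k\to\widehat{\mathcal M}_k$ is injective goes back to Denef and Loeser [DL]; see also [CNS]. I know of no earlier answer.

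**Theorem B.** *For every field $k$ of characteristic zero, the map $\mathcal M_k\to\widehat{\mathcal M}_k$ is not injective. There are two smooth projective rational fivefolds over $\mathbb Q$ whose difference vanishes in $\widehat{\mathcal M}_k$ and has infinite order in $\mathcal M_k$.*

We do not decide the thirteen listed values of $d$ other than $6$. Nor do we decide whether K3 partners have the same class in $\widehat{\mathcal M}_{\mathbb C}$.

**Method.** By Iritani's blow-up theorem [I1], the blocks of the quantum connection behave additively. This is the idea behind the atoms of Katzarkov, Kontsevich, Pantev and Yu [KKPY].

A single K3 surface has no quantum corrections, but a family does. We show that the block of a suitable family determines a point of $C$ over a field of power series. For an arbitrary variety, we add the points given by all such blocks. The sum has a well-defined limit in $\mathrm{Pic}(C)$, because a Jacobian contains no rational curves.

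The correspondence between partners and cusps comes from mirror symmetry; see [Ma]. The modularity of the fifth derivative of a K3-fibre prepotential goes back to the physics literature [KLT].

## 2. Blocks and additive invariants

Cohomology has complex coefficients. The letter $\Omega$ denotes an algebraically closed field containing $\mathbb C$.

### 2.1. Modules and blocks

A *module* over $\Omega$ consists of the following data.

- A ring $\mathcal O=\Omega[[x]]$ in a finite nonempty set of variables $x^i$, and a finite free $\mathcal O[[z]]$-module $\mathcal H$.
- A flat connection on $\mathcal H[z^{-1}]$, with components $\nabla_i$ along $\partial/\partial x^i$ and $\nabla_z$ along $z\partial_z$, such that $z\nabla_i$ and $z\nabla_z$ preserve $\mathcal H$.
- A horizontal endomorphism $\epsilon$ of $\mathcal H[z^{-1}]$ with $\epsilon^2=0$ and $z\epsilon\mathcal H\subset\mathcal H$.

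The generalized eigenspace decomposition of $z\nabla_z$ on $\mathcal H/(x,z)\mathcal H$ lifts uniquely to a $z\nabla_z$-stable decomposition of $\mathcal H$. This is the usual splitting lemma. At each order in $(x,z)$ one solves an equation $U'T-TU=B$, where $U$ and $U'$ have disjoint spectra.

The summands are also stable under $T=z\nabla_i$ and $T=z\epsilon$. Indeed $[z\nabla_z,T]=zT$, so the lowest-order term of an off-diagonal component of $T$ satisfies $U'T=TU$ and vanishes.

We call the summands *blocks*. Their formation commutes with field extension and with pull-back along maps of formal germs.

### 2.2. The module of a variety

Fix a connected smooth projective variety $S$. Fix also a class $\gamma\in H^*(S)$ that is a product of degree-two classes, and a class $f\in H^2(S)$ with $\gamma f^2=0$. We allow $S=\mathrm{pt}$, $\gamma=1$, $f=0$.

An *$S$-variety* is a connected smooth projective variety $W$ with a morphism to $S$. Let $\mathrm{Eff}(W)$ be the monoid of effective curve classes, modulo torsion, that are contracted in $S$.

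We use the big quantum product $\star$ on $H^{\rm ev}(W)$. We set to zero the Novikov monomials $Q^\beta$ of all non-contracted classes; these span an ideal. By the divisor equation, classes from $H^2(S)$ then act by cup product. Hence so does $\gamma$, and $\star$ descends to
$$\bar H(W)=H^{\rm ev}(W)/\ker(\gamma\,\cup).$$

Write the parameter as $s=\sum s^i\alpha_i$ in a homogeneous basis with $\alpha_0=1$. Put $y^\beta=Q^\beta e^{s\cdot\beta}$. Assign the degrees $\deg y^\beta=2c_1\cdot\beta$ and $\deg s^i=2-\deg\alpha_i$.

Let $A_W$ be the ring of finite sums of homogeneous series $\sum_{\beta\in\mathrm{Eff}(W)}p_\beta y^\beta$, where each $p_\beta$ is a polynomial in the $s^i$ with $\deg\alpha_i\ne2$. This ring is stable under all $\partial/\partial s^i$. By the dimension, unit and divisor axioms, it contains the structure constants of $\star$. Let $K_W$ be its fraction field.

The quantum connection is
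$$\nabla_i=\partial_i+z^{-1}\alpha_i\star,\qquad \nabla_z=z\partial_z-z^{-1}E\star+\tfrac12(\deg-\dim W),$$
where $E=c_1+\sum(1-\frac12\deg\alpha_i)s^i\alpha_i$. Replace $s$ by $s+x$, expand in $x$, and put $\epsilon=f/z$. This makes
$$\mathcal H_W=\bar H(W)\otimes\overline{K_W}[[x,z]]$$
a module over $\overline{K_W}$. Its blocks are the *blocks of $W$*.

### 2.3. Limits in a Picard group

Let $k$ be a purely transcendental extension of $\mathbb C$. Let $R$ be the ring of all formal series $\sum c_{\beta,m}Q^\beta u^m$, with $c_{\beta,m}\in k$, $\beta\in\mathrm{Eff}(W)$, and finitely many variables $u$. The ring $A_W$ is a subring of a ring of this kind.

A *weight* is a function $\ell(\beta,m)=\omega\cdot\beta+c|m|$ of one of two types:

- *positive*: $\omega$ is a real ample class and $c>0$;
- *integral*: $\omega$ is an integral nef class and $c\in\mathbb Z_{\ge0}$.

A weight takes a discrete set of values, so it defines initial forms $\mathrm{in}_\ell$. For a positive weight these are finite sums. Thus $R$ is a domain, initial forms are multiplicative, and every weight defines a valuation.

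Let $C$ be a smooth projective complex curve, and let $\xi\in\mathrm{Pic}_C(\mathrm{Frac}\,R)$. Embed the relevant component of the Picard scheme in projective space. Represent $\xi$ by a vector $F$ with entries in $R$.

**Lemma 2.1.** *The reduction of $\xi$ with respect to a positive weight is a complex point $\lim\xi$, independent of the weight. Moreover, for any weight $\ell$:*

1. *if $\mathrm{in}_\ell F$ is a finite sum, it is a scalar multiple of a complex vector;*
2. *if $\mathrm{in}_\ell F$ is a scalar multiple of a complex vector, that vector represents $\lim\xi$.*

*Proof.* The vector $\mathrm{in}_\ell F$ satisfies the homogeneous equations of the component. If it is a finite sum, it defines a rational map from a rational variety to a translate of an abelian variety. Such a map is constant. This proves (1), and shows that reductions for positive weights are complex points.

Let $\ell$ be any weight and $\ell'$ a positive one. For small $\delta>0$, the weight $(1-\delta)\ell+\delta\ell'$ is positive. By discreteness, its initial form is a subsum of $\mathrm{in}_\ell F$. So the reduction is locally constant along any segment of positive weights, and is therefore independent of the weight. The same observation proves (2). ∎

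Being a reduction map, $\lim$ is a group homomorphism.

### 2.4. Blow-ups

Let $b:\widetilde W\to W$ be the blow-up of a connected smooth centre $i:Z\hookrightarrow W$ of codimension $r\ge2$. Let $D$ be the exceptional divisor. Let $V$ run through the list $W,Z,\dots,Z$, with $r-1$ copies of $Z$.

Take $R$ as in §2.3, with $k=\mathbb C(\mathfrak q^{1/(2r-2)})$ and with $u$ the coordinates on $H^{\rm ev}(\widetilde W)$. Send the Novikov monomials of $\widetilde W$, $W$ and $Z$ respectively to
$$Q^{b_*\beta}\mathfrak q^{-D\cdot\beta},\qquad Q^\beta,\qquad Q^{i_*\beta}\mathfrak q^{-c_1(N_{Z/W})\cdot\beta/(r-1)}.\tag{2.1}$$

**Iritani's theorem** ([I1, Theorems 1.1 and 5.18]; see [I2, §2] for degrees and parity). *There are classes $\sigma_V\in H^{\rm ev}(V)\otimes R$ with the following properties.*

- *The degree-two component of $\sigma_V|_{Q=u=0}$ has complex coefficients.*
- *The Jacobian of $u\mapsto(\sigma_V)_V$ is invertible over $R$.*
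- *There is an isomorphism $\Psi:H^{\rm ev}(\widetilde W)\otimes R[[z]]\to\bigoplus_VH^{\rm ev}(V)\otimes R[[z]]$ that identifies the quantum connection of $\widetilde W$ with the sum of the pull-backs by $\sigma_V$ of the quantum connections of the $V$. This holds in the directions $u$, $z$ and $\xi Q\partial_Q$, for $\xi\in H^2(W)$.*

Here $\nabla_{\xi Q\partial_Q}=\xi Q\partial_Q+z^{-1}\xi\star$, and $\xi Q\partial_Q$ multiplies $Q^\beta$ by $\xi\cdot\beta$. We have restricted Iritani's statement to even classes, enlarged the coefficient ring, and set the non-contracted monomials to zero.

Put $\sigma_{\widetilde W}=u$. For $V$ in the list, and for $V=\widetilde W$, define $\rho_V:A_V\to R$ by (2.1) and the substitution $s=\sigma_V$.

**Proposition 2.2.** *The maps $\rho_V$ are well defined and injective, and they commute with $\lim$. After extending scalars along them to $\overline{\mathrm{Frac}\,R}$, the blocks of $\widetilde W$ are exactly the blocks of the members $V$ of the list, pulled back along submersions.*

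*Proof.* Fix an integral ample class $\omega$ on $W$.

*The map $\rho_{\widetilde W}$.* We have $c_1(\widetilde W)=b^*c_1(W)-(r-1)D$. So a monomial $y^\beta s^m$ of given degree is determined by $(b_*\beta,m)$, and $\rho_{\widetilde W}$ is well defined.

Use the weight $b^*\omega\cdot\beta+|m|$ on the source and $\omega\cdot\beta+|m|$ on the target. Both initial forms are finite sums, and they correspond under an injective substitution of monomials. This gives injectivity. By Lemma 2.1 it also gives compatibility with $\lim$.

*The other maps.* These converge $Q$-adically. Use the weight $\ell=\omega\cdot\beta$ on both sides. For $0\ne g\in A_V$, the initial form $\mathrm{in}_\ell g$ is a finite sum $\sum p_\beta y^\beta$.

The part of $\rho_V(g)$ of that weight is obtained by substituting (2.1) and $s=\sigma_V|_{Q=0}$ in this sum. It is nonzero, because $\sigma_V|_{Q=0}$ is a formal submersion and the functions $e^{s\cdot\beta}$ are linearly independent over polynomials. So $\rho_V$ is injective.

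If $\mathrm{in}_\ell F$ is a scalar multiple of a complex vector, then $\mathrm{in}_\ell\rho_V(F)$ is a multiple of the same vector. Lemma 2.1 now shows that $\rho_V$ commutes with $\lim$.

*The blocks.* For $\xi\in H^2(S)$, the derivation $\xi Q\partial_Q$ vanishes on $R$. Hence $\Psi$ commutes with $\xi\,\cup$. It therefore descends to the spaces $\bar H$ and commutes with $\epsilon$.

Taylor expansion in $u$ identifies $\mathcal H_{\widetilde W}$ with the sum of the pull-backs of the $\mathcal H_V$ along the submersions $x\mapsto\sigma_V(u+x)-\sigma_V(u)$.

It remains to see that different members of the list have no common eigenvalue. The operator $E\star-s^0$ does not depend on $s^0$. Consider the derivation $\partial/\partial\sigma_V^0$ in the coordinate system $(\sigma_V)_V$, extended to $\overline{\mathrm{Frac}\,R}$. It takes the value $1$ on the eigenvalues of $E\star$ coming from $V$, and $0$ on all others. ∎

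**Lemma 2.3.** *Let $\iota$ be a function from isomorphism classes of $S$-varieties to an abelian group. Suppose $\iota(\widetilde W)=\iota(W)+(r-1)\iota(Z)$ for all blow-ups. Then $\iota$ extends to an additive map on $K_0(\mathrm{Var}/S)/(\mathbb L-1)$.*

*Proof.* Let $N$ be a vector bundle of rank $r\ge2$ on $Z$. Using the zero section, consider
$$Z\times0\ \subset\ W=Z\times\mathbb P^1\ \subset\ M=\mathbb P(N\oplus\mathcal O)\times\mathbb P^1.$$
There are two ways to blow up the product of the ideals of $Z$ and $W$ in $M$. One can blow up $Z$ and then the strict transform of $W$. Or one can blow up $W$ and then the preimage $\mathbb P(N)$ of $Z$, which has codimension two. Thus
$$\iota(M)+r\iota(Z)+(r-1)\iota(W)=\iota(M)+(r-1)\iota(W)+\iota(\mathbb P(N)).$$
So $\iota(\mathbb P(N))=r\iota(Z)$.

Consequently $\iota$ respects the relations $[\widetilde W]-[D]=[W]-[Z]$, which present $K_0(\mathrm{Var}/S)$ [Bi, §5]. Finally, $\iota(Z\times\mathbb P^1)=2\iota(Z)$ shows that $\iota$ kills the multiples of $\mathbb L-1$. ∎

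Take $S=\mathrm{pt}$. For each $N$, the number of blocks of rank $N$ then defines an additive map
$$\nu_N:K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L-1)\to\mathbb Z.$$
This is a coarse version of the count of atoms in [KKPY].

## 3. Proof of Theorem B

**Lemma 3.1.** *Let $k$ have characteristic zero, and let $A,B$ be finite étale $k$-schemes. If the Galois modules $\mathbb Z[A(\bar k)]$ and $\mathbb Z[B(\bar k)]$ are isomorphic, then $[A]-[B]\in\bigcap_mF_{-m}$.*

*Proof.* Symmetric powers define a homomorphism $y\mapsto\sum_j\mathrm{Sym}^j(y)t^j$ from the additive group of $\mathcal M_k$ to $1+t\mathcal M_k[[t]]$. It satisfies $\mathrm{Sym}^j(\mathbb Ly)=\mathbb L^j\mathrm{Sym}^j(y)$, by Totaro's lemma [CNS, Chapter 7].

Checking on generators gives $\mathrm{Sym}^j(F_{-m})\subset F_{-mj}$. So for $y\in F_0$ the series $\zeta(y)=\sum_j\mathrm{Sym}^j(y)\mathbb L^{-j}$ converges, and $\zeta(y+y')=\zeta(y)\zeta(y')$.

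Let $n=\deg A$, and let $T_A$ be the Weil restriction of $\mathbb G_m$ from $A$. We claim that
$$[T_A]\,\zeta([A])=\mathbb L^n\quad\text{in }\widehat{\mathcal M}_k.\tag{3.1}$$
This is a form of Rökaeus's formula [R].

To prove it, consider the affine $nN$-space of families of elements of $\bar k[t]/t^N$ indexed by $A(\bar k)$. Stratify it by the sum $j$ of the vanishing orders. For $j<N$, the orders and leading coefficients make the stratum a vector bundle of rank $nN-n-j$ over $\mathrm{Sym}^jA\times T_A$. The rest has codimension at least $N$. Dividing by $\mathbb L^{nN-n}$ and letting $N\to\infty$ gives (3.1).

By hypothesis $T_A\cong T_B$. So $y=[A]-[B]$ satisfies $\zeta(y)=1$, that is,
$$y=-\sum_{j\ge2}\mathrm{Sym}^j(y)\,\mathbb L^{1-j}\quad\text{in }\widehat{\mathcal M}_k.$$
If $y\in F_{-m}$ with $m\ge0$, every term on the right lies in $F_{-m-1}$. Hence so does $y$. Since $y\in F_0$, the lemma follows by induction. ∎

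**Two $G$-sets.** For $p=2,3$ let $G_p=(\mathbb Z/p)^2$. Let $P_p$ be the union of one free orbit and $p$ fixed points. Let $P_p'$ be the disjoint union of the $p+1$ quotients of $G_p$ of order $p$.

The two permutation modules are isomorphic over $\mathbb Z[1/p]$. Each is the sum of $p+1$ trivial modules and the $p+1$ cyclotomic factors of the group ring. So there is a two-term complex $\mathbb Z[P_p]\to\mathbb Z[P_p']$ on which a power of $p$ is null-homotopic.

On the tensor product of the two complexes, both a power of $2$ and a power of $3$ are null-homotopic. It is therefore contractible. Hence $\mathbb Z[A]\cong\mathbb Z[B]$ as modules over $G=(\mathbb Z/6)^2$, where
$$A=(P_2\times P_3)\sqcup(P_2'\times P_3'),\qquad B=(P_2\times P_3')\sqcup(P_2'\times P_3).$$
The set $A$ has exactly one free orbit, and $B$ has none.

**Two surfaces.** Choose a geometrically connected étale $\mathbb Z/6$-cover $\widetilde D\to D$ of smooth projective curves of genus at least two over $\mathbb Q$. For example, divide $y^2=x^3+1$ by its rational subgroup of order six, and pull this isogeny back along a ramified double cover.

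The group $G$ acts freely on $Y=\widetilde D\times\widetilde D$. Put $Y_A=(Y\times A)/G$ and $Y_B=(Y\times B)/G$. Both are finite étale over $D\times D$.

Lemma 3.1 applies to the fibres over every scheme point of $D\times D$. Fix $m$. Spreading out the relation from generic points and using Noetherian induction gives $[Y_A]-[Y_B]\in F_{2-m}\subset\mathcal M_{\mathbb Q}$. So the difference vanishes in $\widehat{\mathcal M}_k$.

The components of $Y_A$ and $Y_B$ are quotients $Y/G'$, which contain no rational curves. On each of them $E\star$ is $s^0$ plus a nilpotent operator. So each has a single block, of rank
$$b_{\rm ev}(Y/G')=[G:G']\,\chi(D)^2+b_{\rm odd}(Y/G').$$
For $G'\ne1$ this is smaller than $N=b_{\rm ev}(Y)$. Therefore $\nu_N([Y_A]-[Y_B])=1$.

Embed $Y_A$ and $Y_B$ in $\mathbb P^5_{\mathbb Q}$ and blow up each of them. The two fivefolds differ by $(\mathbb L+\mathbb L^2)([Y_A]-[Y_B])$. On this class $\nu_N$ takes the value $2$, so it has infinite order in $\mathcal M_{\mathbb C}$.

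Any relation over $k$ holds over a finitely generated subfield, and that subfield embeds in $\mathbb C$. This proves Theorem B. ∎

## 4. A cubic differential on $X_0^+(d)$

From now on $d\ge2$, $C=X_0^+(d)$ and $q=e^{2\pi i\tau}$.

### 4.1. A cusp form

The series $\vartheta=\sum_{k\in\mathbb Z}q^{k^2/4d}\mathfrak e_k$ takes values in $\mathbb C[\mathbb Z/2d]$. It has weight $1/2$ for the Weil representation. For $n=1,2,3$, form its Rankin–Cohen bracket with the Eisenstein series $E_{10-2n}$:
$$B_n=\binom{9-n}{n}^{-1}\sum_{i=0}^n(-1)^i\binom{9-n}{n-i}\binom{n-\frac12}{i}E_{10-2n}^{(i)}\,\vartheta^{(n-i)}.$$
The derivatives are taken with respect to $q\,d/dq$. Each $B_n$ is a cusp form of weight $21/2$. The coefficients of $q\mathfrak e_0$ in $B_1,B_2,B_3$ are $-30$, $-9$ and $-15/4$. Put
$$\phi=(3B_1-10B_2)+\sqrt2\,(B_1-5B_2+4B_3)=\sum\phi(m,r)q^m\mathfrak e_r.$$
Then
$$\phi(1,0)=0,\qquad\phi(\tfrac14,d)=0.\tag{4.1}$$
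The second equality holds because all exponents in the $\mathfrak e_d$-component are at least $d/4$.

Let $\Delta$ be the discriminant form, and write $\phi/\Delta=\sum\Phi(D,r)q^{D/4d}\mathfrak e_r$. For $D<0$ we have
$$\Phi(D,r)=\sum_{k\equiv r\ (2d),\ k^2=D+4d}(p_1+\sqrt2\,p_2)(k^2/4d),\tag{4.2}$$
where $p_1(x)=x(3-10x)$ and $p_2(x)=x(1-x)(1-4x)$.

For $e\|d$, define $u_e\in\mathbb Z/2d$ by $u_e\equiv-1\pmod{2e}$ and $u_e\equiv1\pmod{2d/e}$. Put
$$N_k^{(e)}=\sum_{j\mid k}j^{-3}\,\Phi(k^2/j^2,\,u_ek/j),\qquad \Theta_e=-\frac1d\sum_{k\ge1}k^5N_k^{(e)}q^k\Big(\frac{dq}q\Big)^3.\tag{4.3}$$
Write $\Theta=\Theta_1$.

### 4.2. Modularity

Let $\mathcal P$ be the lattice of polynomials $P(\tau)=da\tau^2+b\tau+c$ with $(a,b,c)\in\mathbb Z^3$. Put $D=b^2-4dac$. Call $P$ *positive* if $D<0<a$.

We use the following standard facts [GKZ; BO, §2]. The stabilizer of $\mathcal P$ in $PSL_2(\mathbb R)$ is generated by $\Gamma_0(d)$ and the $w_e$. The group $\Gamma_0(d)$ fixes $b\bmod2d$, and $w_e$ multiplies it by $u_e$. So $\Gamma$ is the subgroup acting on $b\bmod 2d$ by $\pm1$.

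The next lemma is an instance of the theta lift studied in [ABS]. We include a direct proof in the style of [GKZ]. The sign $\doteq$ means equality up to a nonzero constant depending only on $d$.

**Lemma 4.1.** *For $\mathrm{Im}\,\tau\gg0$,*
$$\Theta_e\doteq\sum_{P\text{ positive}}\Phi(D,u_eb)\,|D|^{5/2}\,P(\tau)^{-3}\,d\tau^3.$$
*Hence $\Theta$ extends to a $\Gamma$-invariant meromorphic cubic differential on $\mathbb H$, meromorphic at the cusps, and $\Theta_e=w_e^*\Theta$.*

*Proof.* Permuting the components by $u_e$ preserves modularity of $\phi/\Delta$. The computation uses nothing else, so we give it for $e=1$.

Write $\mathbf e(x)=e^{2\pi ix}$. For fixed $(D,r)$ with $D\equiv r^2\pmod{4d}$, put
$$G_n(l)=\sum_{\alpha\in(\mathbb Z/n)^\times}\ \sum_{\substack{b\bmod2dn\\ b\equiv r\,(2d)}}\mathbf e\Big(\frac{\alpha(D-b^2)}{4dn}+\frac{bl}{2dn}\Big),$$
$$S_a(k)=\sum_{\substack{b\bmod 2da,\ b\equiv r\,(2d)\\ b^2\equiv D\,(4da)}}\mathbf e\Big(\frac{bk}{2da}\Big).$$
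Detect the condition $a\mid(D-b^2)/4d$ by additive characters modulo $a$, and group the characters by their order $n$. This gives
$$S_a(k)=\sum_{jn=a,\ j\mid k}n^{-1}G_n(k/j).\tag{4.4}$$

Apply Rademacher's formula in weight $-3/2$, with Shintani's formula for the Weil representation [Br, Chapter 1]. It reads
$$\Phi(l^2,l)\doteq l^{-5/2}\sum_{D<0,\,r}\Phi(D,r)|D|^{5/4}\sum_{n\ge1}n^{-3/2}G_n(l)\,I_{5/2}\Big(\frac{\pi l\sqrt{|D|}}{dn}\Big).$$
By (4.4),
$$k^5N_k^{(1)}\doteq k^{5/2}\sum_{D<0,\,r}\Phi(D,r)|D|^{5/4}\sum_{a\ge1}a^{-1/2}S_a(k)\,I_{5/2}\Big(\frac{\pi k\sqrt{|D|}}{da}\Big).$$

Up to a constant, this is the $k$-th Fourier coefficient of the sum over $P$. To see this, write $P=da(v^2+y^2)$ with $v=\tau+b/2da$ and $y=\sqrt{|D|}/2da$, and apply Poisson summation. On a horizontal line above $iy$, the integral $\int(v^2+y^2)^{-3}\mathbf e(-kv)\,dv$ vanishes for $k\le0$. For $k>0$ it is a constant times $(k/y)^{5/2}I_{5/2}(2\pi ky)$.

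The sum over $P$ is a finite combination of absolutely convergent Poincaré series. The remaining claims follow, using $\Phi(D,-r)=\Phi(D,r)$. ∎

### 4.3. The stabilizer

**Lemma 4.2.** *The differential $\Theta$ has poles, and its stabilizer in $PSL_2(\mathbb R)$ is $\Gamma$.*

*Proof.* Let $\tau_0\in\mathbb H$ be the root of a positive $P$ with $\gcd(a,b,c)=1$. The coefficient of $(\tau-\tau_0)^{-3}d\tau^3$ in $\Theta$ does not depend on the local coordinate. By (4.2) and Lemma 4.1, it is a fixed nonzero constant times $R_1+\sqrt2R_2$, where
$$R_i=\sum(1-x)p_i(x),\qquad x=k^2/4d.$$
The sum runs over the integer solutions of
$$j\ge1,\qquad k\equiv jb\pmod{2d},\qquad k^2+j^2|D|=4d.\tag{4.5}$$
The $R_i$ are rational, so the stabilizer preserves both of them.

*The case $D<-4$.* Two distinct solutions would give a nonzero multiple $kj'-k'j$ of $2d$ with
$$(kk'+jj'|D|)^2+|D|(kj'-k'j)^2=16d^2.$$
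This is impossible, so there is at most one solution. If $R_2>0$, then $0<x<1/4$. The ratio $p_2/p_1$ is strictly decreasing on that interval, so $(R_1,R_2)$ then determines $x$.

*The cases $D=-4$ and $D=-3$.* The solutions correspond to the generators $(k+j\sqrt D)/2=\sqrt d\,e^{i\theta}$ of the ideal $\mathbb Zd+\mathbb Z\frac{b+\sqrt D}2$, taken up to sign. Here $x=\cos^2\theta$, and real generators contribute zero. Summing over units gives
$$R_1=-\sin^22\theta\quad(D=-4),\qquad R_2=-\tfrac3{16}\sin^23\theta\quad(D=-3).$$
So $R_1$ and $R_2$ are not both positive.

Let $\mathcal P_1$ be the set of positive $P$ with $D=1-4d$ and $b\equiv\pm1\pmod{2d}$. For a primitive member of $\mathcal P_1$, the unique solution of (4.5) has $x=1/4d$. There $R_1,R_2>0$, so $\Theta$ has a pole.

By the two cases above, any point with the same $(R_1,R_2)$ has a solution with $k=\pm1$. It is then the root of $jP\in\mathcal P_1$. A positive polynomial is determined by its root and its discriminant. So an element $g$ of the stabilizer sends primitive members of $\mathcal P_1$ into $\mathcal P_1$.

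The following triples, and those obtained by exchanging $a$ and $c$, are primitive members of $\mathcal P_1$:
$$(1,\pm1,1),\qquad(1,2d-1,d),\qquad(1,2d+1,d+2).$$
If $d$ is even, they span $\mathcal P$. If $d$ is odd, every member of $\mathcal P_1$ has three odd coordinates, so half-differences of members lie in $\mathcal P$. In that case the displayed triples and their half-differences span $\mathcal P$.

In both cases $g\mathcal P\subset\mathcal P$. Since $g$ has determinant one, equality holds. Finally $g$ acts on $b\bmod 2d$ by $\pm1$, because it sends $(1,1,1)$ into $\mathcal P_1$. Hence $g\in\Gamma$. ∎

### 4.4. Differential invariants

Consider $\theta(t)\,dt^3$ with $\theta\in\Omega[[t]]$ and $\theta(0)\neq0$. A substitution $t\mapsto at/(1+bt)$ puts it in the form $(1+\sum_{n\ge2}a_nt^n)\,dt^3$. This form is unique up to multiplying $t$ by a cube root of unity.

Let $J$ run through the monomials $a_{n_1}\cdots a_{n_l}$ with $3\mid\sum n_i$. Each $J$ is a universal polynomial in $\theta(0)^{-1}$ and the coefficients of $\theta$. Two germs are Möbius equivalent exactly when all their invariants $J$ agree.

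Evaluating $J$ on the germ of $\Theta$ at a variable point gives a function $J(\Theta)\in\mathbb C(C)$.

**Lemma 4.3.** *The functions $J(\Theta)$ generate $\mathbb C(C)$.*

*Proof.* Suppose they agree at two points $\tau_1,\tau_2$ that are neither zeros nor poles of $\Theta$. Then some $g\in PSL_2(\mathbb C)$ has $g\tau_1=\tau_2$ and $g^*\Theta=\Theta$ near $\tau_1$. This identity holds on the connected set $\mathbb H\cap g^{-1}\mathbb H$.

The poles of $\Theta$ accumulate at every point of $\partial\mathbb H$, while $g^*\Theta$ is meromorphic on $g^{-1}\mathbb H$. So $g^{-1}\mathbb H$ misses $\partial\mathbb H$ and lies in $\mathbb H$. By symmetry $g\mathbb H=\mathbb H$, and Lemma 4.2 gives $g\in\Gamma$. Thus the $J(\Theta)$ separate general points of $C$. ∎

## 5. The cusp invariant

Let $n=\dim S\ge2$. Let $\gamma\in H^{2n-2}(S)$ and $f\in H^2(S)$ satisfy $\int_S\gamma f=1$. By hard Lefschetz, $\gamma$ is a product of degree-two classes. So §2 applies.

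Let $\mathcal H$ be a block of rank six. Let $\eta\in\mathcal O$ be one sixth of the trace of $-z\nabla_z$ on $\mathcal H/z\mathcal H$. Put
$$\nabla_i'=\nabla_i-z^{-1}\partial_i\eta,\qquad\nabla_z'=\nabla_z+z^{-1}\eta+\tfrac{n+2}2.$$
Below, $[\epsilon]$ means adjoining a variable of square zero. A *frame* is a basis $v_0,v_1,v_2$ of $\mathcal H[z^{-1}]$ over $\mathcal O((z))[\epsilon]$ satisfying three conditions.

- **(F1)** We have $\nabla_i'v_j=0$ and $\nabla_z'v_j=\kappa\epsilon v_j$, for some $\kappa\in\Omega$.
- **(F2)** We have $\mathcal H\subset\bigoplus\mathcal O[\epsilon][[z]]v_j$. The $z^0$-coefficients of the elements of $\mathcal H$ span the $\mathcal O[\epsilon]$-line through a vector $v_0+a_1v_1+a_2v_2$.
- **(F3)** The function $t=a_1\bmod\epsilon$ satisfies $t(0)=0$ and $dt(0)\ne0$. Moreover $a_2-a_1^2/2=\epsilon h(t)$, for some $h\in\Omega[[t]]$ with $h^{(5)}(0)\ne0$.

Geometrically, the line in (F2) traces a first-order deformation of a conic. Up to a constant, $h^{(5)}dt^3$ is its Laguerre–Forsyth cubic differential.

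**Lemma 5.1.** *The values $J(\mathcal H):=J(h^{(5)}dt^3)$ do not depend on the frame. Neither the existence of a frame nor these values changes under extension of $\Omega$ or pull-back along a submersion.*

*Proof.* The space $\bigoplus\Omega[\epsilon]v_j$ is the common kernel of the $\nabla_i'$ and $(\nabla_z')^2$. So two frames differ by a matrix in $GL_3(\Omega[\epsilon])$, and they define the same line in (F2).

Modulo $\epsilon$, this matrix maps a formal arc of the conic $a_0a_2=a_1^2/2$ into that conic. It therefore preserves the conic. Hence the two parameters are related by
$$\tilde t=\frac{at+b}{ct+c'},\qquad ac'-bc=1.$$
The matrix multiplies $a_0a_2-a_1^2/2$ by a scalar and adds $\epsilon$ times a constant quadratic form. Evaluating on the line gives
$$(ct+c')^4\,\tilde h(\tilde t)=h(t)+(\text{a polynomial of degree}\le4).$$
Differentiating five times gives $\tilde h^{(5)}d\tilde t^3=h^{(5)}dt^3$, by Bol's identity.

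Frames extend to larger fields and pull back along submersions. Conversely, a frame of a pull-back restricts to a frame along any section on which $dt(0)\ne0$. Such a section exists.

Finally, suppose a frame exists over a larger field. Fix a bound on its pole orders. Its coefficients solve countably many polynomial equations over $\Omega$ in countably many unknowns, where extra unknowns express invertibility. Since $\Omega$ is uncountable and algebraically closed, the Nullstellensatz for countably generated algebras gives a solution over $\Omega$. ∎

Call a block *modular* if it has a frame and there is a $\mathbb C$-embedding $p:\mathbb C(C)\to\Omega$ with $p(J(\Theta))=J(\mathcal H)$ for all $J$. By Lemma 4.3, $p$ is unique. We regard it as a point $p(\mathcal H)\in C(\Omega)$. By Lemmas 4.3 and 5.1, modularity and the point $p(\mathcal H)$ are unaffected by field extension and by pull-back along a submersion.

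For an $S$-variety $W$, form the divisor $\sum p(\mathcal H)$ over its modular blocks. The Galois group of $K_W$ permutes the blocks and their points compatibly. So the divisor defines a point $\xi_W\in\mathrm{Pic}_C(K_W)$. Define the **cusp invariant**
$$\iota(W)=\lim\xi_W\in\mathrm{Pic}(C).$$

**Proposition 5.2.** *The cusp invariant induces an additive map*
$$\iota:K_0(\mathrm{Var}_{\mathbb C(S)})/(\mathbb L-1)\to\mathrm{Pic}(C),$$
*which sends the generic fibre of $W$ to $\iota(W)$.*

*Proof.* For a blow-up, Proposition 2.2 gives $\rho_{\widetilde W}(\xi_{\widetilde W})=\sum_V\rho_V(\xi_V)$. Taking limits gives $\iota(\widetilde W)=\iota(W)+(r-1)\iota(Z)$. By Lemma 2.3, $\iota$ is defined on $K_0(\mathrm{Var}/S)/(\mathbb L-1)$.

Suppose $W$ does not dominate $S$. Then the top-degree class $\gamma f$ pulls back to zero, so $\epsilon=0$ on $\mathcal H_W$. No block has a frame, and $\iota(W)=0$. Such $W$ generate the kernel of the surjection $K_0(\mathrm{Var}/S)\to K_0(\mathrm{Var}_{\mathbb C(S)})$. ∎

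## 6. Proof of Theorem A

### 6.1. Spreading out

Let $T=U^2\oplus E_8(-1)^2\oplus\langle-2d\rangle$, so that $T^*/T=\mathbb Z/2d$. Let $\mathcal F$ be the moduli space of quasi-polarized K3 surfaces of degree $2d$, with Hodge class $\lambda$. Let $\mathcal F^\circ\subset\mathcal F$ be the polarized locus. Choose a finite level cover $M\to\mathcal F^\circ$ that is a smooth fine moduli space.

For $m>0$, let $Z(m,r)$ be the Heegner divisor. On the period domain it is $\sum v^\perp$, summed over the $v\in T^*$ of class $r$ with $v^2=-2m$.

The surface $X_e$ has the same transcendental Hodge lattice as $X$, with the gluing to the polarization multiplied by $u_e$. Choose an isometry of $T$ that preserves the period domain and induces $u_e$. It gives an automorphism $g_e$ of $\mathcal F$ that preserves $\mathcal F^\circ$ and sends $X$ to $X_e$. We have
$$g_e^*Z(m,r)=Z(m,u_er),\qquad g_e^*\lambda=\lambda.\tag{6.1}$$

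All these objects are defined over a countable algebraically closed field $k_0\subset\mathbb C$. A very general $X$ lies over the generic point of $\mathcal F_{k_0}$. There is then an isomorphism of fields $\mathbb C\cong\overline{\mathbb C(\mathcal F)}$ over $k_0(\mathcal F)$.

Assume $\sum n_e[X_e]=0$ modulo $\mathbb L-1$. Transport this relation along the isomorphism. It then holds over a finite extension $K$ of $\mathbb C(\mathcal F)$, which we choose so that all the $g_e$ lift to $K$-points of $M$.

Let $S^\circ$ be a resolution of the normalization of $\mathcal F^\circ$ in $K$. The lifts extend to morphisms $S^\circ\to M$ and give smooth polarized families $\mathcal X_e^\circ\to S^\circ$. Choose smooth projective compactifications $\mathcal X_e\to S$, unchanged over $S^\circ$. Then $n=\dim S=19$, and
$$\sum n_e[\mathcal X_{e,K}]=0\quad\text{in }K_0(\mathrm{Var}_{\mathbb C(S)})/(\mathbb L-1).\tag{6.2}$$

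### 6.2. The class $\gamma$

We use a consequence of theorems of Borcherds, Bruinier and Bergeron–Li–Millson–Moeglin; see [P, Theorem 3.15] and [BLMM]. *For every cusp form $\phi$ of weight $21/2$ and of the type of $\vartheta$, there is a linear functional on $H^2(\mathcal F)=\mathrm{Pic}(\mathcal F)\otimes\mathbb C$ with $Z(m,r)\mapsto\phi(m,r)$ and $\lambda\mapsto0$.* Apply this to the form $\phi$ of §4.1.

The complement of $\mathcal F^\circ$ is the image of the hyperplanes $\delta^\perp$, for $\delta\in T$ with $\delta^2=-2$. By Eichler's criterion it has one component, or two if $d\equiv1\pmod4$. Their classes lie in the span of $Z(1,0)$ and $Z(\frac14,d)$.

These classes span the kernel of $H^2(\mathcal F)\to H^2(\mathcal F^\circ)$, because $\mathcal F$ is a rational homology manifold. By (4.1), our functional vanishes on that kernel. Also $H^2(\mathcal F^\circ)\to H^2(S^\circ)$ is injective, because $S^\circ\to\mathcal F^\circ$ is proper, surjective and generically finite.

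So the functional extends to $H^2(S^\circ)$. By Poincaré duality we get a compactly supported class $\gamma\in H^{2n-2}_c(S^\circ)$ with
$$\gamma\cdot Z(m,r)=\phi(m,r),\qquad\gamma\cdot\lambda=0.\tag{6.3}$$

Denote its image in $H^{2n-2}(S)$ also by $\gamma$. Divisor classes extend to $S$ and $\phi\ne0$, so there is $f\in H^2(S)$ with $\int\gamma f=1$. We use the cusp invariant for $(S,\gamma,f)$.

### 6.3. Gromov–Witten invariants

**Lemma 6.1.** *Let $G_k\in H^2(S^\circ)$ be the push-forward of the virtual class of unpointed genus-zero stable maps of degree $k>0$ to the fibres of $\mathcal X_e^\circ$. Then $\gamma\cdot G_k=N_k^{(e)}$.*

*Proof.* This is the Gromov–Witten/Noether–Lefschetz correspondence [MP, Theorem 1]. It is stated there over a complete curve. We use the two local computations in its proof [MP, §3].

By base change, it suffices to compute $G_k$ on $M$. Split the space of stable maps according to the class $\beta$ in the relative Picard scheme.

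If $\beta\in\mathbb ZH$, the virtual class is $-\lambda$ times the reduced class. Its push-forward is a multiple of $\lambda$.

Otherwise $\beta$ stays algebraic along a smooth local divisor $\beta^\perp$. For dimension reasons its contribution is a multiple of that divisor. Restricting to a transversal disc shows that the multiple is the reduced invariant of $\beta$. By the Yau–Zaslow formula for all classes [KMPS], this invariant is
$$\sum_{j\mid\beta}j^{-3}\,\delta\big((\beta/j)^2/2\big),\qquad\text{where }1/\Delta=\sum\delta(i)q^i.$$

Classes of degree $l$ have the form $\frac l{2d}H+v$, with $v\in T^*$ of class $l$. Hence on $M$, modulo $\lambda$,
$$G_k=\sum_{jl=k}j^{-3}\sum_{m>0}\delta\Big(\frac{l^2}{4d}-m\Big)Z(m,l).$$
Pull back to $S^\circ$ and apply (6.1) and (6.3). The result is the formula for $N_k^{(e)}$ in (4.3). ∎

### 6.4. The block of a K3 family

**Proposition 6.2.** *We have $\iota(\mathcal X_e)=[\infty_e]$.*

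*Proof.* Write $\mathcal X=\mathcal X_e$, $\bar H=\bar H(\mathcal X)$ and $N_k=N_k^{(e)}$.

*Step 1: the classical ring.* Since $\gamma$ has compact support in $S^\circ$, the product $\gamma a$ depends only on $a|_{\mathcal X^\circ}$.

The period map is dominant, so the monodromy invariants in $H^2$ of a fibre are spanned by $H$. By the Leray spectral sequence, $H^2(\mathcal X^\circ)=\mathbb CH\oplus H^2(S^\circ)$. As $H^{2n}_c(S^\circ)$ is spanned by $\gamma f$, the degree-two part of $\bar H$ is spanned by $f$ and an extension of $H$.

Add a multiple of $f$ to $H$ so that $\int\gamma H^3=0$. We also have $\int\gamma fH^2=2d$ and $\gamma f^2=0$. The pairing $\int\gamma ab$ is perfect on $\bar H$, and it pairs degree $i$ with degree $6-i$. Therefore
$$\bar H=\mathbb C[H,f]/(H^3,f^2).$$
The class $c_1(\mathcal X)$ vanishes on smooth fibres, so its image in $\bar H$ is $-\kappa f$ for some $\kappa\in\mathbb C$.

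*Step 2: the quantum ring.* In an invariant $\langle\gamma a_1,a_2,\dots,a_l\rangle_\beta$ with $\beta\ne0$, the class $\gamma$ is pulled back from $S$ to the space of stable maps. So the invariant vanishes unless $\beta$ is represented in a fibre over $S^\circ$.

In that case $c_1\cdot\beta=0$. Moreover $\beta=k\beta_1$, where $k=H\cdot\beta$ and $\beta_1$ is a fixed rational class. Write $y^\beta=q^k$.

By the dimension and unit axioms, the invariant vanishes unless every $a_i$ has degree two. It then equals $N_k\prod(a_i\cdot\beta)$, by the divisor equation and Lemma 6.1.

Write the image in $\bar H$ of the degree-two part of $x$ as $tH+t'f$. The only product of basis monomials with a quantum correction is
$$H\star H=H^2+Y(t)\,fH,\qquad Y(t)=\frac1{2d}\sum_kk^3N_kq^ke^{kt}.$$
Let $\eta$, $s_4$ and $s_6$ be the components of $s+x$ in $\bar H$ of degrees $0$, $4$ and $6$. Then $E=\eta-\kappa f-s_4-2s_6$. So $E\star$ has the single eigenvalue $\eta$, and $\mathcal H_{\mathcal X}$ is one block of rank six.

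*Step 3: a frame.* For $a\in\bar H$ of degree $2j$, put
$$\widehat a=z^{-j}\exp\big(-(t'f+s_4+s_6)/z\big)\,a.$$
Extend this map $\mathcal O$-linearly. Substituting in the formulas of §2.2 gives
$$\widehat{fa}=\epsilon\widehat a,\qquad\nabla_z'\widehat a=\kappa\epsilon\widehat a,\qquad\nabla_i'\widehat a=(\partial_it)\,\widehat{H\star a}.$$

Choose a power series $F(t)$ with $F'''=Y$. Define $v_0,v_1,v_2$ by
$$\begin{aligned}
\widehat{H^2}&=v_2,\\
\widehat H&=(1+\epsilon F'')\,v_1+\big(t+\epsilon(tF''-F')\big)v_2,\\
\widehat 1&=v_0+(t+\epsilon F')\,v_1+\big(\tfrac12t^2+\epsilon(tF'-2F)\big)v_2.
\end{aligned}$$
Differentiating in $t$ shows that the $v_j$ satisfy (F1).

For $a$ of degree $2j$ we have $a=z^j\big((1+\epsilon t')\widehat a+O(z)\big)$ in this basis. So (F2) holds, with the vector $\widehat1$.

Finally $a_2-a_1^2/2=-2\epsilon F$. Thus $h=-2F$, and
$$h^{(5)}(t)\,dt^3=-\frac1d\sum_kk^5N_k\,(qe^t)^k\,dt^3.$$
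This is the Taylor expansion of $\Theta_e$ at a variable point $\tau$, in the Möbius coordinate $t=2\pi i(\tau'-\tau)$. Its constant term is nonzero because $\Theta_e\ne0$. So (F3) holds.

*Step 4: the limit.* It follows that $J(\mathcal H_{\mathcal X})$ is the $q$-expansion of $J(\Theta_e)=J(\Theta)\circ w_e$. So the block is modular. Its point $p:\mathbb C(C)\to K_{\mathcal X}$ sends a function $g$ to the $q$-expansion of $g\circ w_e$.

On such series, every positive weight is a positive multiple of the $q$-adic valuation. Hence $p$ reduces to the cusp $w_e\infty$. ∎

Apply Proposition 5.2 to the relation (6.2). By Proposition 6.2 we get $\sum n_e[\infty_e]=0$ in $\mathrm{Pic}(C)$. This proves Theorem A. ∎
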